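\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{question}[proposition]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SL}{\mathsf{SL}}
\DeclareMathOperator{\PSL}{\mathsf{PSL}}
\DeclareMathOperator{\gap}{gap}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}

\begin{document}

\title{Primitive Anosov representations onto $\SL(n,\Zb)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $n\geq 4$ and $k\geq 3$, we construct primitive Anosov representations of the free group of rank $k$ whose image is exactly $\SL(n,\Zb)$. As a consequence, $\SL(n,\Zb)$ has infinitely many Nielsen classes of generating $k$-tuples that are not redundant. Waldhausen's question on presentations thus has a negative answer for these lattices for every non-minimal number of generators, and the arithmetic analogue of Wiegold's conjecture fails. The same holds for every finite index subgroup when $k$ is even and large.
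\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A generating $k$-tuple of a group $G$ is an epimorphism from the free group $F_k$ to $G$, and $\Aut(F_k)$ acts on such epimorphisms by precomposition. The orbits are called \emph{Nielsen classes}. They are the connected components of the (extended) product replacement graph of $G$. The orbits of $\Aut(F_k)\times\Aut(G)$ are called \emph{$T$-systems}. A generating tuple is \emph{redundant} if it is Nielsen equivalent to a tuple containing the identity, that is, if its kernel contains a primitive element. Waldhausen asked whether every generating tuple of non-minimal size is redundant. Wiegold's conjecture predicts that a finite simple group has a single $T$-system for each $k\geq 3$. Both problems are surveyed by Lubotzky in \cite{Lub}.

Waldhausen's question has a positive answer for free groups by Nielsen's theorem, for closed surface groups by Louder \cite{Lou}, and for finite solvable groups by Dunwoody \cite{Dun}. Avni and Garion \cite{AG} proved that a finite simple group of Lie type has a single Nielsen class of generating $k$-tuples once $k$ exceeds a bound depending only on its Lie rank. Cantat, Dupont and Martin-Baillon \cite{CDM} recently obtained analogous rigidity results for compact Lie groups. For general finitely generated groups, counterexamples were found by Noskov \cite{Nos} and Evans \cite{Eva}.

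A geometric obstruction to redundancy comes from Minsky's \emph{primitive stable} representations \cite{Min}, extended to higher rank by Kim--Kim \cite{KK} and studied as \emph{primitive Anosov} representations by Wang \cite{Wan}. Minsky and Moriah \cite{MM} built primitive stable representations into $\PSL(2,\Cb)$ of free groups of large rank, with discrete images of small rank. Cohen and Vigdorovich \cite{CV} built primitive stable representations with dense image in non-compact simple Lie groups, for every even $k$. In these constructions the image is not a group prescribed in advance.

This leaves open the case of the most classical higher rank lattices. The group $\SL(n,\Zb)$ is $2$-generated. By \cite{AG}, if $k$ is large with respect to $n$, then all its generating $k$-tuples become Nielsen equivalent in $\PSL(n,\Zb/p)$, for every prime $p$. Are they already Nielsen equivalent in $\SL(n,\Zb)$? Are they at least redundant? To our knowledge, neither question had been answered for any $n\geq 3$ and $k\geq 3$. We answer both in the negative for all $n\geq 4$ and $k\geq 3$.

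Write $\gap(g)=\sigma_1(g)/\sigma_2(g)$ for the ratio of the two largest singular values of a matrix $g$, and fix a basis of $F_k$.

\begin{definition}\label{def-PA}
A representation $\rho:F_k\to\SL(n,\Rb)$ is \emph{primitive Anosov} if there exist $c>0$ and $\theta>1$ such that
\[\gap(\rho(w))\geq c\,\theta^{|w|}\]
whenever $w$ is a subword of a power of a cyclically reduced primitive word.
\end{definition}

By \cite{Wan}, this amounts to being $1$-Anosov in restriction to the closure of the union of the axes of primitive elements. Our main result is the following.

\begin{theorem}\label{thm-main}
Let $n\geq 4$ and $k\geq 3$. There exist primitive Anosov representations of $F_k$ with image $\SL(n,\Zb)$ that are injective and Anosov on every proper free factor of $F_k$. They form infinitely many orbits under $\Aut(F_k)\times\Aut(\SL(n,\Zb))$.
\end{theorem}

In terms of generating tuples, we obtain:

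\begin{corollary}\label{cor-main}
For $n\geq 4$ and $k\geq 3$, the group $\SL(n,\Zb)$ has infinitely many $T$-systems of generating $k$-tuples in which any $k-1$ entries of any tuple freely generate a free group. None of these tuples is redundant. In particular, the product replacement graph of $\SL(n,\Zb)$ has infinitely many connected components for every $k\geq 3$.
\end{corollary}

The guiding idea is due to Tholozan and Wang \cite{TW}. They construct surface group representations that are Anosov along simple geodesics without being Anosov. To do so they pass to a finite cover, where a degeneration can be placed along a geodesic that the relevant subflow avoids. We apply this principle to a degeneration that is strong enough to turn the image into a lattice.

We start from an Anosov group $B^+\subset\SL(n,\Zb)$, an element $u\in B^+$ and a transvection $z$, placed so that $u$ and $zuz^{-1}$ generate a finite index subgroup of $\SL(n,\Zb)$. In a product of elements of $B^+$ and of $z^{\pm1}$, a serious loss of norm can only occur at a pattern $z^{\pm1}gz^{\pm1}$ in which $g$ commutes with $u$. Primitive elements of $B^+*\langle z\rangle$ do contain such patterns. We therefore pass to a finite index subgroup $B$ of $B^+$, and let $z$ join two \emph{different} sheets of the corresponding cover. In the resulting free group $B*\langle x\rangle$, the bad patterns can only be read as $xgx^{-1}$ or $x^{-1}gx$, and Whitehead's lemma excludes these from primitive words. Unlike \cite{TW}, we do not induce the representation from the cover, so the dimension does not change.

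\subsection{Further results and open questions}

\subsubsection{Finite index subgroups}
The proof of Theorem \ref{thm-main} uses torsion in $\SL(n,\Zb)$, but the phenomenon does not depend on it.

\begin{theorem}\label{thm-index}
Let $n\geq 4$ and let $\Gamma$ be a finite index subgroup of $\SL(n,\Zb)$. For every sufficiently large even integer $k$, Theorem \ref{thm-main} and Corollary \ref{cor-main} hold with $\Gamma$ in place of $\SL(n,\Zb)$.
\end{theorem}

\subsubsection{Other lattices}
Our argument does not cover $n=3$, because Proposition \ref{prop-gen} needs three conjugates of a transvection in a common unipotent group. It also says nothing about cocompact lattices.

\begin{question}
Is $\SL(3,\Zb)$ the image of primitive Anosov representations of free groups of arbitrarily large rank? Is this true of some cocompact lattice of higher rank?
\end{question}

\subsection{Structure of the paper}
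Section \ref{sec-free} exhibits a pattern that never occurs in a primitive word. Section \ref{sec-anosov} gives a lower bound for the singular value gap of long products, and provides the Anosov groups from which we start. Section \ref{sec-construction} contains the construction and the proof of surjectivity. Section \ref{sec-nielsen} distinguishes the Nielsen classes and concludes.

\section{Separable and filling elements of free groups}\label{sec-free}

\subsection{Whitehead graphs}
Let $F$ be a free group of finite rank at least $2$. An element is \emph{separable} if it lies in a proper free factor, and \emph{filling} otherwise. Primitive elements are separable. Free factors are closed under taking roots, so the roots and the non-zero powers of a filling element are filling.

Fix a basis of $F$, and call \emph{letters} its elements and their inverses. The \emph{Whitehead graph} $W(w)$ of a cyclically reduced word $w$ has the letters as vertices. It has an edge between $y$ and $y'^{-1}$ for each pair $yy'$ of cyclically consecutive letters of $w$. We say that a graph is \emph{$2$-connected} if it is connected and has no cut vertex.

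\begin{theorem}[Whitehead \cite{Whi}, Stallings \cite{Sta}]\label{thm-wh}
If a cyclically reduced word $w$ is separable, then $W(w)$ is not $2$-connected. If $w$ is filling, then in some basis the Whitehead graph of its cyclic reduction is $2$-connected.
\end{theorem}

\begin{lemma}\label{lem-coset}
Every coset of a finite index subgroup of $F$ contains a filling element.
\end{lemma}

\begin{proof}
Write the coset as $hN$ with $h\neq 1$. Choose a reduced word $c$ that contains every reduced word of length two, and such that there is no cancellation in $hc$, $cc$ or $ch$. Take $l\geq 1$ with $c^l\in N$. Then $hc^l$ is cyclically reduced and its Whitehead graph contains the complete graph. It is filling by Theorem \ref{thm-wh}.
\end{proof}

\subsection{A forbidden pattern}
The next statement is a variation on the blocking words of Minsky \cite{Min}. It is essential that the two exponents of $x$ are opposite, since $xg$ is primitive for every $g\in B$.

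\begin{proposition}\label{prop-block}
Let $F=B*\langle x\rangle$, where $B$ is free of rank at least $2$, and use a basis made of $x$ and a basis of $B$. Let $g$ be a filling element of $B$. Then no cyclically reduced separable word of $F$ contains $xgx^{-1}$ or $x^{-1}gx$.
\end{proposition}

\begin{proof}
By symmetry, suppose that the cyclically reduced separable word $w$ contains $xgx^{-1}$. Write $w$ cyclically as $h_1x^{e_1}\cdots h_sx^{e_s}$ with $h_i\in B$ and $e_i=\pm1$. Consider the automorphisms of $F$ that act on $B$ by some $\alpha\in\Aut(B)$ and send $x$ to $pxq$, with $p,q\in B$. They preserve this form and the signs $e_i$, and they replace $g$ by $q\alpha(g)q^{-1}$.

By Theorem \ref{thm-wh}, we can choose $\alpha$ and $q$ so that $g$ is cyclically reduced and $W(g)$ is $2$-connected. The choice of $p$ does not affect $g$. We make it so as to minimize the cyclic length of $w$.

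Let $y_1$ and $y_2$ be the first and last letters of $g$. The subword $xgx^{-1}$ contributes to $W(w)$ a copy of $W(g)$ in which the edge from $y_2$ to $y_1^{-1}$ is subdivided by the vertex $x$. This subgraph is $2$-connected, and it contains every vertex except $x^{-1}$. Since $W(w)$ is not $2$-connected, the vertex $x^{-1}$ has a single neighbour $y$. This means that every occurrence of $x$ in the cyclic words $w$ and $w^{-1}$ is preceded by $y$. The first letter of a maximal power of $x$ is preceded by a letter of $B$, so $y\in B$. The automorphism $x\mapsto y^{-1}x$ then shortens $w$, a contradiction.
\end{proof}

We call a reduced word \emph{admissible} if it is a subword of a cyclically reduced separable word. The words appearing in Definition \ref{def-PA} are admissible.

\section{Anosov groups and products of matrices}\label{sec-anosov}

We use Euclidean and operator norms, and set $\bar g=g/\|g\|$. For a vector $v$ and a linear form $\varphi$, we denote by $v\otimes\varphi$ the map $\xi\mapsto\varphi(\xi)v$. We have
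\begin{equation}\label{eq-gap}
\gap(g)=\|g\|^2/\|{\wedge}^2g\|.
\end{equation}
Multiplying $g$ on either side by a fixed invertible matrix changes $\gap(g)$ by a bounded factor.

\subsection{Sparse groups}
A representation $\rho$ of a finitely generated group into $\SL(n,\Rb)$ is \emph{(projective) Anosov} if $\gap(\rho(h))\geq c\,\theta^{|h|}$ for some $c>0$, $\theta>1$ and all $h$, where $|h|$ is a word length. This is the characterization of \cite{KLP,BPS}. Such a representation has finite kernel, and the group is hyperbolic. A subgroup is \emph{Anosov} if its inclusion is.

Let $H$ be an infinite Anosov subgroup. As $h$ leaves every finite subset of $H$, the matrices $\bar h$ accumulate only on rank one matrices $a\otimes\alpha$. The lines $[a]$ obtained in this way form the \emph{limit set} $\Lambda(H)\subset\Pb(\Rb^n)$. The lines $[\alpha]$ form the limit set of the transposed group.

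\begin{theorem}[Glorieux--Monclair--Tholozan \cite{GMT}, Pozzetti--Sambarino--Wienhard \cite{PSW}]\label{thm-dim}
If $H$ is Anosov and $\sum_{h\in H}\gap(h)^{-s}<\infty$, then $\Lambda(H)$ has Hausdorff dimension at most $s$.
\end{theorem}

\begin{definition}
An infinite subgroup $H$ of $\SL(n,\Rb)$ is \emph{sparse} if it is Anosov and $\sum_{h\in H}\gap(h)^{-1/2}<\infty$.
\end{definition}

Sparseness passes to finite index subgroups and to the transposed group. It holds for a cyclic group generated by a matrix with $n$ distinct positive eigenvalues.

\subsection{Transverse pairs}
In this subsection, $H$ is sparse and $S$ is a finite union of sets $\gamma H\gamma'$, with $\gamma,\gamma'\in\SL(n,\Rb)$. A pair $(v,\varphi)$ is \emph{transverse to $S$} if $\varphi(a)\neq0$ and $\alpha(v)\neq0$ for every limit $a\otimes\alpha$ of a sequence $\bar g_i$, where the $g_i\in S$ are distinct.

The second part of the following proposition is a ping-pong estimate of a classical kind.

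\begin{proposition}\label{prop-prod}
The transverse pairs form a set $\Omega\times\Omega^*$, where $\Omega\subset\Pb(\Rb^n)$ and $\Omega^*\subset\Pb((\Rb^n)^*)$ are open and of full measure. Let $(v,\varphi)$ be such a pair.
\begin{enumerate}
\item There is a neighbourhood $U$ of $(v,\varphi)$ such that all but finitely many $g\in S$ satisfy $\varphi'(gv')\neq0$ for every $(v',\varphi')\in U$.
\item There exist $C\geq1$ and $\eta>0$ with the following property. Let $g_0,\dots,g_s\in S$ satisfy $\varphi(g_iv)\neq0$ for $0<i<s$. Let $y_1,\dots,y_s\in\SL(n,\Rb)$ be such that each $\bar y_i$ is within $\eta$ of $\pm\overline{v\otimes\varphi}$. Then $w=g_0y_1g_1\cdots y_sg_s$ satisfies
\[\|w\|\geq C^{-s-1}\prod_{i=1}^s\|y_i\|,\qquad
\gap(w)\geq C^{-s-1}\prod_{i=1}^s\gap(y_i)\prod_{i=0}^s\gap(g_i).\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem \ref{thm-dim}, the lines $[a]$ in the definition of transversality form a compact set of Hausdorff dimension at most $1/2$. This set can be covered by balls whose radii have arbitrarily small sum, and the hyperplanes meeting a ball of radius $r$ have measure $O(r)$. The hyperplanes that meet the set therefore form a closed set of measure zero. The same argument applies to the lines $[\alpha]$, which proves the first assertion.

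Normalize $v$ and $\varphi$ to have norm $1$. By compactness, $|\varphi(a)\alpha(v)|$ is bounded below on the set of limits $a\otimes\alpha$, and this persists near $(v,\varphi)$. Part (1) follows. It also follows that there is $\delta\in(0,1]$ such that every $g\in S$ satisfies
\[\|\bar gv\|\geq\delta,\qquad\|\varphi\circ\bar g\|\geq\delta,\qquad\text{and either }\varphi(gv)=0\text{ or }|\varphi(\bar gv)|\geq\delta.\]

Set $\eta=\delta^2/8$, and assume $s\geq1$ since the case $s=0$ is trivial. Call a vector $\xi$ \emph{good} if $\|\xi\|\leq5/4$ and $|\varphi(\xi)|\geq3\delta/4$. If $\xi$ is good, then
\[\bar y_i\xi=\pm\varphi(\xi)(v+\varepsilon)\quad\text{with}\quad\|\varepsilon\|\leq\frac{5\eta}{3\delta}\leq\frac\delta4.\]
The vector $\bar g_{i-1}(v+\varepsilon)$ is again good if $i>1$, and it has norm at least $3\delta/4$ if $i=1$. Start from a unit vector whose image under $\bar g_s$ is good, and apply this $s$ times. We get
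\[\|w\|\geq(3\delta/4)^{s+1}\prod\|y_i\|\prod\|g_i\|.\]
The first inequality follows because $\|g_i\|\geq1$. The second follows from \eqref{eq-gap}, because the norm of $\wedge^2$ is submultiplicative. We can take $C=(4/3\delta)^2$.
\end{proof}

\begin{lemma}\label{lem-flag}
Assume $n\geq3$, and let $E$ be a finite set of non-scalar real matrices. There is an integral pair $(a,\alpha)$ transverse to $S$, with $\alpha(a)=0$, such that $\alpha(ga)\neq0$ for every non-scalar $g\in S\cup E$.
\end{lemma}

\begin{proof}
The pairs $([a],[\alpha])$ with $\alpha(a)=0$ form a connected real analytic manifold in which rational points are dense. Its two projections are submersions, so it contains a transverse pair. Near that pair, Proposition \ref{prop-prod}(1) leaves only finitely many matrices $g$ to consider. For each non-scalar $g$, the equation $\alpha(ga)=0$ defines a proper analytic subset.
\end{proof}

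If $a$ and $\alpha$ are non-zero and integral with $\alpha(a)=0$, the \emph{transvection} $z=1+a\otimes\alpha$ lies in $\SL(n,\Zb)$, and $z^m=1+m\,a\otimes\alpha$. For $n\geq3$ we have
\begin{equation}\label{eq-transv}
\gap(z^m)=\|z^m\|\geq|m|,\qquad\overline{z^m}\longrightarrow\pm\overline{a\otimes\alpha}\quad\text{as }m\to\pm\infty.
\end{equation}

\subsection{Sparse subgroups of $\SL(n,\Zb)$}
Throughout this subsection $n\geq3$.

\begin{lemma}\label{lem-seed}
There exist a companion matrix $b\in\SL(n,\Zb)$ with distinct eigenvalues and an involution $r\in\SL(n,\Zb)$ that generate a sparse, Zariski dense subgroup isomorphic to $\langle b\rangle*\langle r\rangle\simeq\Zb*\Zb/2$.
\end{lemma}

\begin{proof}
Set $\beta_i=2^{n+1}-2-n2^i$ for $1\leq i\leq n$. These integers decrease and sum to zero, and their pairwise differences are distinct multiples of $n$. Put $c_j=\beta_1+\dots+\beta_j\geq0$, with $c_0=0$. Let $b$ be the companion matrix of
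\[\sum_{j=0}^n(-1)^jM^{c_j}X^{n-j}.\]
For a large integer $M$, a single term dominates at each point $X=M^{\beta_i\pm1/4}$, and the signs at these two points are opposite. So $b\in\SL(n,\Zb)$ has positive eigenvalues $\lambda_i$ with $M^{\beta_i-1/4}<\lambda_i<M^{\beta_i+1/4}$. In particular, the ratios $\lambda_i/\lambda_j$ for $i\neq j$ are pairwise distinct and different from $1$.

Let $L=\log b$ and $r_0=\mathrm{diag}(-1,-1,1,\dots,1)$. Apply Lemma \ref{lem-flag} to $S=\langle b\rangle$, with $E$ consisting of $r_0$, $L$ and the spectral projectors of $b$. This gives a pair $(a,\alpha)$. Set $z=1+a\otimes\alpha$ and $r=z^Nr_0z^{-N}$. As $N\to\infty$,
\[N^{-2}r\longrightarrow-\alpha(r_0a)\,a\otimes\alpha\neq0,\]
so $\gap(r)\to\infty$. For large $N$, Proposition \ref{prop-prod}(2) applies to every normal form $w=b^{j_0}rb^{j_1}\cdots rb^{j_s}$ of the free product. It gives
\[\gap(w)\geq K^{-s-1}\gap(r)^s\,\theta^{|j_0|+\dots+|j_s|},\]
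where $K$ and $\theta>1$ do not depend on $N$. For large $N$, this bound grows exponentially with the word length, and the sum of the $\gap(w)^{-1/2}$ converges. The representation of $\Zb*\Zb/2$ then has finite, hence trivial, kernel, and its image is sparse.

The Lie algebra $\mathfrak h$ of the Zariski closure contains $L$ and $rLr$. We have
\[N^{-4}rLr\longrightarrow\alpha(r_0a)^2\alpha(La)\,a\otimes\alpha.\]
By the choice of $E$, all entries of this limit in an eigenbasis of $b$ are non-zero. The same is true of $rLr$ for large $N$. Now $\mathfrak h$ is invariant under $\mathrm{Ad}(b)$, which has distinct eigenvalues different from $1$ on the root spaces. So $\mathfrak h$ contains every root space and equals $\mathfrak{sl}_n$.
\end{proof}

The next lemma is only needed for Theorem \ref{thm-index}.

\begin{lemma}\label{lem-add}
Let $H\subset\SL(n,\Zb)$ be sparse and torsion-free, and let $\gamma\in\SL(n,\Zb)$ with $\gamma\notin\pm H$. There is a transvection $z\in\SL(n,\Zb)$ such that, for all large $N$, the group generated by $H$ and $\gamma z^N$ is sparse and isomorphic to $H*\Zb$.
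\end{lemma}

\begin{proof}
Let $S=H\cup H\gamma\cup\gamma^{-1}H\cup\gamma^{-1}H\gamma$. Its only scalar element is the identity. Take $(a,\alpha)$ from Lemma \ref{lem-flag}, and set $z=1+a\otimes\alpha$ and $y=\gamma z^N$. A reduced expression $w=h_0y^{\pm1}h_1\cdots y^{\pm1}h_s$ equals $g_0z^{\pm N}g_1\cdots z^{\pm N}g_s$, with $g_i\in S$ and $g_i\neq1$ for $0<i<s$. Proposition \ref{prop-prod}(2) and \eqref{eq-transv} give
\[\gap(w)\geq K^{-s-1}N^s\prod\gap(h_i),\]
with $K$ independent of $N$. We conclude as in Lemma \ref{lem-seed}.
\end{proof}

\section{Construction of primitive Anosov epimorphisms}\label{sec-construction}

We can now give a precise version of the existence statements.

\begin{theorem}\label{thm-precise}
Let $n\geq4$. Suppose either that $\Gamma=\SL(n,\Zb)$ and $k\geq3$, or that $\Gamma$ has finite index in $\SL(n,\Zb)$ and $k$ is even and large enough. There exist a decomposition $F_k=B*\langle x\rangle$, a constant $C$, and epimorphisms $\rho_m:F_k\to\Gamma$, indexed by an infinite set of positive integers $m$, with the following properties.
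\begin{enumerate}
\item There are $c>0$ and $\theta>1$ such that $\gap(\rho_m(w))\geq c\,\theta^{|w|}$ for every admissible word $w$.
\item If $w$ is primitive and not conjugate into $B$, then the spectral radius of $\rho_m(w)$ is at least $m/C$.
\end{enumerate}
\end{theorem}

Let $\Gamma(q)$ denote the kernel of the reduction $\SL(n,\Zb)\to\SL(n,\Zb/q)$. We use three classical facts, valid for $n\geq3$.
\begin{itemize}
\item For $c\neq0$, the elementary matrices $1+cE_{ij}$, $i\neq j$, generate a finite index subgroup of $\SL(n,\Zb)$ \cite{Tit}.
\item Every finite index subgroup of $\SL(n,\Zb)$ contains some $\Gamma(q)$. This is the congruence subgroup property \cite{BMS}.
\item If $H\subset\SL(n,\Zb)$ is finitely generated and Zariski dense, there is an integer $q$ such that $\Gamma(q)\subset H\,\Gamma(N)$ for every $N\geq1$. This is strong approximation \cite{Wei,Nor}. We call such a $q$ a \emph{level} of $H$. Its multiples are also levels.
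\end{itemize}

\subsection{Two conjugate matrices that generate a lattice}
For $u\in\SL(n,\Zb)$ and $v\in\Rb^n$, set
\[\varphi_v=\det(v,uv,\dots,u^{n-2}v,\;\cdot\;),\qquad D(v)=\varphi_v(u^{n-1}v).\]
The following computation is in the spirit of the arithmeticity criteria of Venkataramana \cite{Ven} and Singh--Venkataramana \cite{SV}.

\begin{proposition}\label{prop-gen}
Let $n\geq4$, let $v\in\Zb^n$ satisfy $D=D(v)\neq0$, and let $z=1+v\otimes\varphi_v$. For $m\neq0$, the group
\[H=\langle u,\ z^muz^{-m}\rangle\]
has finite index in $\SL(n,\Zb)$. It surjects onto $\SL(n,\Zb/N)$ for every $N$ coprime to $mD$.
\end{proposition}

\begin{proof}
Write $v_j=u^jv$ and $\varphi_j=\varphi_v\circ u^{-j}$. Then
\begin{equation}\label{eq-pair}
\varphi_i(v_j)=
\begin{cases}
0&\text{if }0\leq j-i\leq n-2,\\
\pm D&\text{if }j-i\in\{-1,\,n-1\}.
\end{cases}
\end{equation}
Let $X_j=m\,v_j\otimes\varphi_j$, so that $u^jz^mu^{-j}=1+X_j$. By \eqref{eq-pair}, $X_iX_j=0$ when $0\leq j-i\leq n-2$. The group $H$ contains the conjugates of $z^muz^{-m}u^{-1}$ by the powers of $u$, which are
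\[d_j=(1+X_j)(1-X_{j+1})=1+Y_j,\qquad\text{where }Y_j=X_j-X_{j+1}.\]

Let $J$ be the set of $j\in\{0,\dots,n-2\}$ such that $1+c\,v_j\otimes\varphi_0\in H$ for some integer $c$ dividing a power of $mD$. We show that $J=\{0,\dots,n-2\}$. We use that the matrices $1+e\otimes\varphi_0$, for $e\in\ker\varphi_0$, form a group in which the vectors $e$ add. We also use that
\[g(1+e\otimes\varphi_0)g^{-1}=1+ge\otimes\varphi_0\qquad\text{whenever }\varphi_0\circ g=\varphi_0.\]

\emph{Step 1: $2\in J$.} Since $n\geq4$, we have $X_iX_j=0$ for $0\leq i\leq j\leq2$. So every product of four of $X_0,X_1,X_2$ vanishes, and the only non-zero product of three is $X_2X_1X_0$. The group commutator $[[d_1,d_0],d_0]$ is therefore equal to
\[1+Y_1Y_0Y_0-2Y_0Y_1Y_0+Y_0Y_0Y_1=1+X_2X_1X_0=1\pm m^3D^2\,v_2\otimes\varphi_0.\]

\emph{Step 2: if $j\in J$ and $j\leq n-3$, then $j+1\in J$.} By \eqref{eq-pair}, we have $\varphi_0\circ d_j=\varphi_0$ and $d_jv_j=v_j\pm mD\,v_{j+1}$. Conjugate $1+c\,v_j\otimes\varphi_0$ by $d_j$ and divide by the original matrix. The result is $1\pm cmD\,v_{j+1}\otimes\varphi_0$. Together with Step 1, this gives $n-2\in J$.

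\emph{Step 3: if $j\in J$ and $j\geq1$, then $j-1\in J$.} Conjugation by $u^{-1}$ shows that $H$ contains some $g=1+c\,v_{j-1}\otimes\varphi_{-1}$, with $c$ dividing a power of $mD$. We have $\varphi_0\circ g=\varphi_0$ and $gv_{n-2}=v_{n-2}+cD\,v_{j-1}$. Since $n-2\in J$, we conclude as in Step 2.

Now let $R=\Zb[1/mD]$. The vectors $v_0,\dots,v_{n-1}$ form a basis of $R^n$, so $v_0,\dots,v_{n-2}$ form a basis of $R^n\cap\ker\varphi_0$. Hence, for every $e\in R^n\cap\ker\varphi_0$, the group $H$ contains $1+c\,e\otimes\varphi_0$ for some power $c$ of $mD$. Conjugating by $u^i$, the same holds with $\varphi_i$ in place of $\varphi_0$.

By \eqref{eq-pair}, the matrix $(\varphi_i(v_{j-1}))_{0\leq i,j\leq n-1}$ is triangular with diagonal entries $\pm D$. So $\varphi_0,\dots,\varphi_{n-1}$ is a basis of the dual of $R^n$. In the dual basis of $R^n$, the group $H$ contains all the matrices $1+cE_{ij}$, $i\neq j$, for a suitable power $c$ of $mD$. They generate a group commensurable with $\SL(n,\Zb)$. Modulo an integer $N$ coprime to $mD$, they generate $\SL(n,\Zb/N)$.
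\end{proof}

\subsection{Attaching a transvection to a finite cover}

\begin{definition}
A \emph{covering datum} is a quadruple $(B^+,B,t,u)$ such that:
\begin{itemize}
\item $B^+$ is a sparse subgroup of $\SL(n,\Zb)$;
\item $B$ is a finite index subgroup of $B^+$ that is free of rank at least $2$;
\item $t\in B^+\setminus B$ normalizes $B$;
\item $u\in B$ has $n$ distinct complex eigenvalues, and every non-trivial element of $B^+$ commuting with $u$ is a filling element of $B$.
\end{itemize}
\end{definition}

Fix such a datum, with $n\geq4$.

\begin{lemma}\label{lem-v}
For every $q\geq1$, every class in $(\Zb/q)^n$ contains a vector $v\in\Zb^n$ such that:
\begin{enumerate}
\item $D(v)\neq0$ and the pair $(v,\varphi_v)$ is transverse to $B^+$;
\item $\varphi_v(gv)\neq0$ for every $g\in B^+$ that does not commute with $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take coordinates $v=(\xi_1,\dots,\xi_n)$ in a complex eigenbasis of $u$. By Vandermonde's formula, $D(v)$ is a non-zero multiple of $\xi_1\cdots\xi_n$, and
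\[\varphi_v=\xi_1\cdots\xi_n\,\Big(\frac{c_1}{\xi_1},\dots,\frac{c_n}{\xi_n}\Big)\]
with non-zero constants $c_i$. The map $[v]\mapsto[\varphi_v]$ is thus birational. On real points, it is a local diffeomorphism outside a proper algebraic subset. By Proposition \ref{prop-prod}, condition (1) holds on a non-empty open subset of $\Pb(\Rb^n)$.

For a matrix $g=(g_{ij})$ in these coordinates,
\[\varphi_v(gv)=\xi_1\cdots\xi_n\sum_{i,j}c_i\,g_{ij}\,\frac{\xi_j}{\xi_i}.\]
This polynomial vanishes identically only if $g$ is diagonal, in which case $g$ commutes with $u$. By Proposition \ref{prop-prod}(1), condition (2) locally involves only finitely many $g$. So (1) and (2) both hold on a non-empty open subset of $\Pb(\Rb^n)$. The vectors of a given class modulo $q$ have dense image in $\Pb(\Rb^n)$, and the lemma follows.
\end{proof}

Take $v$ as in Lemma \ref{lem-v}, and set $\varphi=\varphi_v$ and $z=1+v\otimes\varphi$. Let $F=B*\langle x\rangle$, with a basis as in Proposition \ref{prop-block}. Define
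\[\rho_m:F\to\SL(n,\Zb),\qquad\rho_m|_B=\text{inclusion},\qquad\rho_m(x)=tz^m.\]

\begin{proposition}\label{prop-rho}
For all large $m$, the representation $\rho_m$ satisfies conditions (1) and (2) of Theorem \ref{thm-precise}. Moreover, $t^{-1}\rho_m(F)\,t$ contains $B$ and $z^muz^{-m}$. In particular, $\rho_m(F)$ has finite index in $\SL(n,\Zb)$.
\end{proposition}

\begin{proof}
Let $w=h_0x^{e_1}h_1\cdots x^{e_s}h_s$ be admissible, with $h_i\in B$ and $e_i=\pm1$. Then
\[\rho_m(w)=g_0z^{e_1m}g_1\cdots z^{e_sm}g_s,\]
where each $g_i\in B^+$ is one of $h_i$, $h_it$, $t^{-1}h_i$, $t^{-1}h_it$. We claim that $g_i$ does not commute with $u$ when $0<i<s$.

If $e_i=e_{i+1}$, then $g_i$ is $h_it$ or $t^{-1}h_i$. It lies outside $B$, so it does not commute with $u$. If $e_i=-e_{i+1}$, then $g_i$ is $h_i$ or $t^{-1}h_it$. In this case $h_i\neq1$ because $w$ is reduced, and $h_i$ is not filling in $B$ by Proposition \ref{prop-block}. Conjugation by $t$ is an automorphism of $B$, so $g_i$ is also a non-trivial, non-filling element of $B$. It therefore does not commute with $u$, and the claim is proved.

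By Lemma \ref{lem-v}, we get $\varphi(g_iv)\neq0$ for $0<i<s$. For large $m$, Proposition \ref{prop-prod}(2) and \eqref{eq-transv} give
\[\|\rho_m(w)\|\geq C^{-s-1}m^s,\qquad\gap(\rho_m(w))\geq C^{-s-1}m^s\prod\gap(g_i).\]
Since $B$ is Anosov, $\gap(g_i)\geq c_1\theta^{|h_i|}$ for some $c_1>0$ and $\theta>1$ independent of $m$. Once $m\geq C\theta/c_1$, we obtain $\gap(\rho_m(w))\geq(c_1/C)\,\theta^{|w|}$. This is condition (1).

Now let $w$ be a cyclically reduced primitive word with $s\geq1$ letters $x^{\pm1}$. Its powers are admissible, so $\|\rho_m(w)^l\|\geq C^{-sl-1}m^{sl}$ for all $l\geq1$. The spectral radius of $\rho_m(w)$ is thus at least $(m/C)^s\geq m/C$ when $m\geq C$. This is condition (2).

Finally, $t^{-1}Bt=B$ and $t^{-1}\rho_m(xux^{-1})\,t=z^muz^{-m}$. The last assertion follows from Proposition \ref{prop-gen}.
\end{proof}

It remains to choose covering data for which the image is the prescribed group. The use of strong approximation for this purpose goes back to Margulis and Soifer; see \cite{GM} for a recent account.

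\subsection{Surjections onto $\SL(n,\Zb)$}
Let $k\geq3$ and put $j=k-2$. Let $B^+=\langle b\rangle*\langle r\rangle$ be the group of Lemma \ref{lem-seed}. Consider its projection $\pi$ onto the dihedral group of order $4j$,
\[\Delta=\langle b,r\mid b^2,\ r^2,\ (br)^{2j}\rangle,\]
and set
\[B=\pi^{-1}(\{1,\pi(b)\}),\qquad t=(br)^j.\]
The element $\pi(t)$ is a non-trivial central rotation, so $t$ normalizes $B$ and $t\notin B$.

The reflections $\pi(b)$ and $\pi(r)$ are not conjugate in $\Delta$. Hence $B$ is torsion-free, and it is free by Kurosh's theorem. It has index $2j$ in a group of Euler characteristic $-1/2$, so its rank is $j+1=k-1$. Thus $F=B*\langle x\rangle$ has rank $k$.

The group $B$ is Zariski dense. Let $q$ be a level of $B$ that is divisible by a prime not dividing the discriminant of the characteristic polynomial of $b$. By Lemma \ref{lem-coset}, there is a filling element $u$ of $B$ with
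\[\pi(u)=\pi(b),\qquad u\equiv b\pmod q.\]
Its eigenvalues are distinct by the choice of $q$. Its centralizer in $B^+\simeq\Zb*\Zb/2$ is infinite cyclic, generated by some $u_0$. A power of $\pi(u_0)$ is the reflection $\pi(b)$, which forces $\pi(u_0)=\pi(b)$. So $u_0\in B$. As a root of $u$ it is filling, and so are its non-zero powers. Hence $(B^+,B,t,u)$ is a covering datum.

Since $b$ is a companion matrix, there is $\epsilon\in\Zb^n$ with $\det(\epsilon,b\epsilon,\dots,b^{n-1}\epsilon)=1$. Choose $v\equiv\epsilon\pmod q$ by Lemma \ref{lem-v}. Then $D(v)\equiv1\pmod q$. Let $m$ be large and coprime to $q$, and put $G=t^{-1}\rho_m(F)\,t$.

By Proposition \ref{prop-rho} and the congruence subgroup property, $G$ contains $\Gamma(N)$ for some multiple $N$ of $q$. Let $N_1$ be the largest divisor of $N$ all of whose prime factors divide $q$. Then $q$ divides $N_1$, and $N_1$ is coprime to $mD(v)$. By Proposition \ref{prop-gen}, $G$ surjects onto $\SL(n,\Zb/N_1)$. On the other hand,
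\[\Gamma(N_1)\subset\Gamma(q)\subset B\,\Gamma(N)\subset G.\]
So $G=\SL(n,\Zb)$, and $\rho_m$ is surjective. This proves the first case of Theorem \ref{thm-precise}.

\subsection{Surjections onto finite index subgroups}
Let $\Gamma$ have finite index in $\SL(n,\Zb)$. By Lemma \ref{lem-seed}, it contains a free, sparse, Zariski dense subgroup $H$. Let $q$ be a level of $H$ with $\Gamma(q)\subset\Gamma$.

Choose classes generating $\Gamma/\Gamma(q)$, with as many repetitions as we wish. An Anosov group is hyperbolic, hence of infinite index in $\SL(n,\Zb)$. So each class has a representative that is not in $\pm H'$, for any given sparse group $H'$. We can therefore apply Lemma \ref{lem-add} once for each class, with exponents $N$ divisible by $q$. For every sufficiently large $d$, this produces a sparse free group $B^+$ of rank $d$ such that
\[H\subset B^+\subset\Gamma,\qquad B^+\,\Gamma(q)=\Gamma.\]
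Since $q$ is a level of $H$, we have $B^+\,\Gamma(N)=\Gamma$ for every multiple $N$ of $q$.

Let $B$ be a subgroup of index $2$ in $B^+$, and let $t\in B^+\setminus B$. Then $B$ has rank $2d-1$, so $F=B*\langle x\rangle$ has rank $k=2d$. Choose a homomorphism $\chi:B^+\to\Zb/2$ that is non-trivial on $B$. The coset $\{h\in B:\chi(h)=1\}$ is Zariski dense. It therefore contains an element $h$ whose characteristic polynomial has non-zero discriminant modulo some prime $\ell$.

By Lemma \ref{lem-coset}, there is a filling element $u$ of $B$ with $\chi(u)=1$ and $u\equiv h\pmod\ell$. Its eigenvalues are distinct. If $u_0$ generates its centralizer in $B^+$, then $u$ is an odd power of $u_0$, because $\chi(u)=1$. So $u_0\in B$, and $(B^+,B,t,u)$ is a covering datum as before.

Take any $v$ as in Lemma \ref{lem-v}. Let $q'$ be a level of $B$ that is a multiple of $q$, and let $m$ be a large multiple of $q'$. Then $z^m\in\Gamma(q')$, so $\rho_m(F)\subset\Gamma$ and
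\[\rho_m(F)\,\Gamma(q')=\langle B,t\rangle\,\Gamma(q')=B^+\,\Gamma(q')=\Gamma.\]
By Proposition \ref{prop-rho} and the congruence subgroup property, $\rho_m(F)$ contains some $\Gamma(N)$. It then contains $B\,\Gamma(N)\supset\Gamma(q')$. Hence $\rho_m(F)=\Gamma$, which completes the proof of Theorem \ref{thm-precise}.\qed

\section{Nielsen classes}\label{sec-nielsen}

We now deduce the results of the introduction. Let $\rho_m:F_k\to\Gamma$ be the epimorphisms of Theorem \ref{thm-precise}. They are primitive Anosov by condition (1).

\subsection{Proper free factors}

\begin{proposition}\label{prop-factor}
The restriction of $\rho_m$ to every proper free factor of $F_k$ is injective and Anosov.
\end{proposition}

\begin{proof}
Let $A$ be a non-trivial proper free factor. Its Stallings graph is the union of a finite connected core without vertices of valence one, and of a possibly trivial path joining the base point to the core. Let $p$ be the label of this path. Every element of $A$ has the form $pwp^{-1}$, where $w$ labels a reduced closed path in the core.

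Any reduced path in the core extends to a cyclically reduced closed path. The label of that path is conjugate into $A$, hence separable. So $w$ is admissible. By condition (1), $\gap(\rho_m(a))\geq c'\theta^{|a|}$ for some $c'>0$ and all $a\in A$. Word length in $F_k$ and in $A$ are comparable on $A$, so $\rho_m|_A$ is Anosov. Its kernel is finite, hence trivial.
\end{proof}

\subsection{Infinitely many $T$-systems}
For an epimorphism $\rho:F_k\to\Gamma$, consider the primitive elements $w$ such that $\rho(w)$ has spectral radius at most $R$. Let $R(\rho)$ be the infimum of the $R$ for which these elements span $H_1(F_k,\Qb)$. This number is finite. It is unchanged when $\rho$ is precomposed by an automorphism of $F_k$ or conjugated.

\begin{proof}[Proof of Theorem \ref{thm-main}, Corollary \ref{cor-main} and Theorem \ref{thm-index}]
A family that spans $H_1(F_k,\Qb)$ contains an element that is not conjugate into $B$. By condition (2) of Theorem \ref{thm-precise}, we get $R(\rho_m)\geq m/C$. The group $\Out(\Gamma)$ is finite by Mostow--Margulis rigidity \cite{Mar}, so $R$ takes finitely many values on each $T$-system. The $\rho_m$ therefore lie in infinitely many $T$-systems. Together with Proposition \ref{prop-factor}, this proves Theorem \ref{thm-main} and its analogue for $\Gamma$.

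A tuple in the $T$-system of $\rho_m$ is the image of a basis of $F_k$ under $\rho_m$, followed by an automorphism of $\Gamma$. Any $k-1$ elements of this basis generate a proper free factor, on which $\rho_m$ is injective. The corresponding entries thus freely generate a free group, and none of them is the identity. This proves Corollary \ref{cor-main} and its analogue for $\Gamma$.
\end{proof}

\end{document}
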